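\documentclass[twoside, 12pt]{amsart}
\usepackage[letterpaper,hmargin=1.25in,vmargin=1.3in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ed}{\operatorname{ed}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\gPGL}{\operatorname{\mathbf{PGL}}}
\newcommand{\gSL}{\operatorname{\mathbf{SL}}}
\newcommand{\gGL}{\operatorname{\mathbf{GL}}}
\newcommand{\gmu}{\boldsymbol{\mu}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}

\title[Essential dimension for adjoint groups of type $A$]
{Essential dimension and essential $p$-dimension for adjoint groups of type $A$}
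\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a lower bound for the essential dimension of adjoint groups of type $A$, over an algebraically closed field of characteristic $0$, in which the contributions of different primes add up. It follows that the essential dimension of $\gPGL_{n}$ is strictly larger than all of its essential $p$-dimensions whenever $n$ is divisible by the squares of two distinct primes. As an application, we show that if $n>1$ is not a prime power, then $\gPGL_{n}$ has essential dimension $2$ if and only if all central simple algebras of degree $n$ over extensions of the base field are cyclic.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a linear algebraic group over an algebraically closed field $F$ of characteristic $0$ and let $K/F$ be a field extension. A class $\alpha\in H^{1}(K,G)$ is said to be \emph{defined} over an intermediate field $K_{0}$ of $K/F$ if it lies in the image of
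\[H^{1}(K_{0},G)\to H^{1}(K,G).\]
The smallest transcendence degree over $F$ of such a field is denoted by $\ed(\alpha)$, and the \emph{essential dimension} $\ed(G)$ is the maximum of $\ed(\alpha)$ over all $K$ and $\alpha$. This invariant is due to Buhler and Reichstein \cite{BR, Rei00}; see \cite{Mer13, Rei10} for surveys. For $G=\gPGL_{n}$ it is the number of parameters needed to define a central simple algebra of degree $n$. The problem of computing this number goes back to Procesi \cite{Pro}.

Let $p$ be a prime. We write $\ed_{p}(\alpha)$ for the minimum of $\ed(\alpha_{L})$ over all finite extensions $L/K$ of degree prime to $p$. The maximum of these numbers is the \emph{essential $p$-dimension} $\ed_{p}(G)$. By definition we have
\begin{equation}\label{local}
\ed(G)\geq \max_{p}\,\ed_{p}(G).
\end{equation}
The standard methods for bounding $\ed(G)$ from below work at one prime, so they bound the right hand side of (\ref{local}). Measuring the difference between the two sides is a problem of the second type in the terminology of \cite[\S 5]{Rei10}, and few such problems have been solved. The inequality can be strict for finite groups; for instance, Duncan proved that $\ed(A_{7})=4$ \cite{Dun}. For canonical dimension, Colliot-Th\'el\`ene, Karpenko, and Merkurjev obtained the analogous strict inequality for $\gPGL_{6}$ \cite{CKM}. As far as we know, it has remained open whether (\ref{local}) can be strict for a connected group over an algebraically closed field.

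For $\gPGL_{n}$ the following is known. We have $\ed(\gPGL_{n})=2$ for $n=2,3,6$, and Rost proved that $\ed(\gPGL_{4})=5$ \cite{Ros}. Write $v_{p}(n)$ for the exponent of $p$ in $n$. The number $\ed_{p}(\gPGL_{n})$ depends only on $p$ and $a=v_{p}(n)$, and it equals $2$ if $a=1$ \cite{RY}. For $a\geq 2$, Merkurjev \cite{Mer10a, Mer10b} and Ruozzi \cite{Ruo} showed that
\begin{equation}\label{MR}
(a-1)p^{a}+1\leq \ed_{p}(\gPGL_{p^{a}})\leq p^{2a-2}+1.
\end{equation}
For recent work on the essential $p$-dimension of simple groups we refer to \cite{Ofe, Spl}. If $m$ and $n$ are coprime, then the primary decomposition of algebras gives
\begin{equation}\label{maxsum}
\max\{\ed(\gPGL_{m}),\ed(\gPGL_{n})\}\leq \ed(\gPGL_{mn})\leq \ed(\gPGL_{m})+\ed(\gPGL_{n})
\end{equation}
(see \cite[\S 9]{Rei00}).

Our main result improves the first inequality in (\ref{maxsum}) and shows that (\ref{local}) can be strict already for a simple group (see Corollaries \ref{corPGL} and \ref{corstrict}).

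\begin{theorem}\label{mainintro}
Let $F$ be an algebraically closed field of characteristic $0$.

\noindent$(1)$ For all coprime integers $m,n\geq 2$ we have
\[\ed(\gPGL_{mn})\geq \ed(\gPGL_{n})+2\sum_{\ell\mid m}\big(v_{\ell}(m)-1\big),\]
where $\ell$ runs over the prime divisors of $m$.

\noindent$(2)$ If $n$ is divisible by the squares of two distinct primes, then
\[\ed(\gPGL_{n})\geq \max_{p}\,\ed_{p}(\gPGL_{n})+2.\]
The difference $\ed(\gPGL_{n})-\max_{p}\ed_{p}(\gPGL_{n})$ is unbounded as $n$ varies.
\end{theorem}

The smallest integer covered by (2) is $n=36$. In this case
\[\ed_{2}(\gPGL_{36})=5,\qquad \ed_{3}(\gPGL_{36})=10,\qquad \ed(\gPGL_{36})\geq 12.\]
The proof of (2) does not use the values of $\ed_{p}(\gPGL_{n})$. Hence, for these $n$, every lower bound obtained at a single prime can be increased by at least $2$. We do not determine $\ed(\gPGL_{n})$ exactly, and the theorem gives no improvement when $n$ is squarefree or a prime power.

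Theorem \ref{mainintro} is a special case of a bound for all adjoint groups of type $A$ (Theorem \ref{mainthm}). In this class the left hand side of (\ref{local}) can be more than $5/2$ times the right hand side (Corollary \ref{corratio}).

A central simple algebra of degree $n$ over a field $K\supseteq F$ is \emph{cyclic} if it is isomorphic to a symbol algebra $(a,b)_{n}$ with $a,b\in K^{\times}$. Such an algebra is defined over $F(a,b)$. Albert's problem asks whether every algebra of prime degree $p$ is cyclic (see \cite{ABGV}). A positive answer would give $\ed(\gPGL_{p})=2$. Conversely, this equality only reduces the problem to function fields of surfaces. We show that the converse holds once a second prime divides the degree (see Theorem \ref{thmcyclic}).

\begin{theorem}\label{secintro}
Let $F$ be an algebraically closed field of characteristic $0$ and let $n$ be an integer with at least two distinct prime divisors. Then $\ed(\gPGL_{n})=2$ if and only if every central simple algebra of degree $n$ over every field extension of $F$ is cyclic. In particular, for an odd prime $p$, Albert's problem in degree $p$ has a positive answer over all extensions of $F$ if and only if $\ed(\gPGL_{2p})=2$.
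\end{theorem}

Both theorems follow from an inequality for a direct product (Theorem \ref{product}),
\[\ed(H\times G)\geq r+\ed(G)-z(G).\]
Here $r$ is the number of independent directions in which an $H$-torsor can be forced to ramify, and $z(G)$ is the largest rank of the center of a finite subgroup of $G$ to which all $G$-torsors reduce. For $H=\gPGL_{\ell^{b}}$ one can take $r=2b$, while $z(\gPGL_{n})\leq 2$ for every $n$.

The closest earlier results concern finite groups. The behavior of essential dimension under the product with a finite abelian group is governed by the rank of the center; see Buhler and Reichstein \cite{BR}, Kraft, L\"otscher, and Schwarz \cite{KLS}, and L\"otscher \cite{Lot}. The number $z(G)$ replaces this rank for connected groups. The torsors that force ramification are those of Reichstein and Youssin \cite{RY}, and we use valuations on a field of definition in the manner of \cite{CS, GR, Mer10b, Ofe}. The reduction to finite subgroups is a theorem of Chernousov, Gille, and Reichstein \cite{CGR}. The bound on $z(\gPGL_{n})$ adapts Amitsur's comparison of the generic algebra with algebras over Laurent series fields \cite{Ami}.

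The plan of the paper is the following. Section \ref{prelim} collects facts on generic torsors and defines $z(G)$. In Section \ref{laurent} we prove the inequality for direct products. The two numbers occurring in it are estimated for groups of type $A$ in Section \ref{typeA}, and the main results are deduced in Section \ref{results}.

\section{Generic torsors and finite subgroups}\label{prelim}

This section fixes the notation and lists the results that we quote. Throughout, $F$ is algebraically closed of characteristic $0$, all fields contain $F$, and transcendence degrees are taken over $F$. The letters $G$ and $H$ stand for connected reductive groups over $F$. We write $\Gamma_{K}$ for the absolute Galois group of a field $K$, and homomorphisms from profinite groups are assumed to be continuous. The \emph{rank} of a finitely generated abelian group is its minimal number of generators. It does not increase on passing to a subgroup or a quotient. We fix a compatible system of primitive roots of unity $\zeta_{m}\in F$.

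\subsection{Generic torsors}\label{generic}
Let $V$ be a generically free representation of $G$ and let $U\subseteq V$ be a dense invariant open subset which is the total space of a $G$-torsor $U\to U/G$. The fiber $\beta\in H^{1}(E,G)$ over the generic point, where $E=F(U/G)$, is called a \emph{generic torsor}. We use two standard properties (see \cite[Part I, \S 5]{GMS} and \cite[\S 6]{BF}). First, if $B\subseteq U/G$ is a dense open subset, then every $G$-torsor over a field $K$ is isomorphic to the fiber $U_{x}$ over some point $x\in B(K)$. Second,
\begin{equation}\label{edgeneric}
\ed(\beta)=\ed(G).
\end{equation}

\subsection{Reduction to finite subgroups}\label{finite}
A homomorphism $\varphi:\Gamma_{K}\to G(F)$ with finite image is a $1$-cocycle. We denote its class by $[\varphi]\in H^{1}(K,G)$. Let $S\subseteq G(F)$ be a finite subgroup. A class is \emph{induced} from $S$ if it lies in the image of $H^{1}(K,S)\to H^{1}(K,G)$, that is, if it equals $[\varphi]$ for some homomorphism $\varphi:\Gamma_{K}\to S$.

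We call $S$ \emph{sufficient} if every $G$-torsor over every field is induced from $S$. By \cite{CGR}, the group $G$ has a sufficient finite subgroup. We set
\[z(G)=\max\{\rank Z(S)\,|\, S\subseteq G(F) \text{ is finite and sufficient}\},\]
where $Z(S)$ is the center of $S$. This number is at most the dimension of a faithful representation of $G$.

\begin{lemma}\label{sufficient}
If a generic $G$-torsor is induced from a finite subgroup $S$, then $S$ is sufficient.
\end{lemma}
\begin{proof}
The fiber of $U/S\to U/G$ over a $K$-point $x$ is $U_{x}/S$. It has a $K$-point if and only if $U_{x}$ is induced from $S$. By assumption, the morphism $U/S\to U/G$ thus has a section over a dense open subset $B$. Hence $U_{x}$ is induced from $S$ for every $x\in B(K)$, and every torsor is of this form.
\end{proof}

\subsection{Primary decomposition}\label{primary}
The set $H^{1}(K,\gPGL_{n})$ classifies central simple $K$-algebras of degree $n$. For coprime $m$ and $n$, the tensor product gives a bijection
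\begin{equation}\label{primaryeq}
H^{1}(K,\gPGL_{m})\times H^{1}(K,\gPGL_{n})\simeq H^{1}(K,\gPGL_{mn}),
\end{equation}
which is natural in $K$ (see \cite[\S 4.5]{GS}). Therefore, in any direct product we may replace a factor $\gPGL_{mn}$ by $\gPGL_{m}\times\gPGL_{n}$ without changing $\ed$ or $\ed_{p}$.

An algebra of degree prime to $p$ is split by an extension of degree prime to $p$. Hence the factors $\gPGL_{m}$ with $p\nmid m$ can be omitted in the computation of $\ed_{p}$. We also recall that $\ed_{p}(H\times G)\leq \ed_{p}(H)+\ed_{p}(G)$.

\section{Essential dimension of direct products}\label{laurent}

In this section we study fields of definition of torsors over iterated Laurent series fields and derive a lower bound for $\ed(H\times G)$.

\subsection{Decomposition groups}
Let $v$ be a valuation on a field $K_{0}$ which is trivial on $F$. Assume that its value group is free of rank $d$, and let $E_{0}$ be its residue field. Abhyankar's inequality \cite[\S 3.4]{EP} states that
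\begin{equation}\label{abhyankar}
\trdeg K_{0}\geq d+\trdeg E_{0}.
\end{equation}
Fix an extension of $v$ to an algebraic closure $\overline{K}_{0}$. Let $D\subseteq \Gamma_{K_{0}}$ be its decomposition group and let $I\subseteq D$ be its inertia group. The action on the residue field gives a surjection $\pi:D\to\Gamma_{E_{0}}$ with kernel $I$.

Choose $u_{1},\ldots,u_{d}\in K_{0}^{\times}$ whose values form a basis of the value group. Since $K_{0}$ contains all roots of unity, the formulas
\[\sigma\big(u_{i}^{1/m}\big)=\zeta_{m}^{\chi_{i}(\sigma)}\,u_{i}^{1/m}\qquad (m\geq 1)\]
define a homomorphism $\chi=(\chi_{1},\ldots,\chi_{d}):D\to\Zh^{d}$. As the residue characteristic is $0$, the restriction of $\chi$ to $I$ is an isomorphism \cite[\S\S 5.2--5.3]{EP}. Therefore, setting $D'=\Ker\chi$, we obtain
\begin{equation}\label{split}
D=I\times D',\qquad \chi:I\stackrel{\sim}\to \Zh^{d},\qquad \pi:D'\stackrel{\sim}\to\Gamma_{E_{0}}.
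\end{equation}

Now let $E$ be any field and let $r\geq 1$. The field
\[E_{r}:=E((t_{1}))\cdots((t_{r}))\]
carries a henselian valuation $v$ with value group $\Z^{r}$ and residue field $E$. Its decomposition group is the whole Galois group. Applying (\ref{split}) with $u_{i}=t_{i}$, we identify
\begin{equation}\label{splitlaurent}
\Gamma_{E_{r}}=\Zh^{r}\times\Gamma_{E}.
\end{equation}
The second projection is the restriction to $\overline{E}$. The factor $\Gamma_{E}$ is the absolute Galois group of
\[E_{r,\infty}=\bigcup_{m\geq 1}E((t_{1}^{1/m}))\cdots((t_{r}^{1/m})).\]

For every field $L$ the map $H^{1}(L,G)\to H^{1}(L((t)),G)$ is injective \cite[Proposition 5.4]{Flo}. For products of projective linear groups, the only case needed in Section \ref{results}, this follows from the injectivity of $\Br(L)\to\Br(L((t)))$. Applying it $r$ times and passing to the union, we see that
\begin{equation}\label{injective}
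H^{1}(E,G)\to H^{1}(E_{r,\infty},G)\ \text{ is injective.}
\end{equation}

Let $K_{0}$ be a subfield of $E_{r}$. We always equip it with the restriction of $v$. Its value group is then free of rank $d\leq r$, and its residue field $E_{0}$ is a subfield of $E$. We take $\overline{K}_{0}$ inside an algebraic closure of $E_{r}$ and restrict to it the unique extension of $v$. Restriction of automorphisms gives a homomorphism
\begin{equation}\label{res}
\rho:\Gamma_{E_{r}}\to D\subseteq\Gamma_{K_{0}}.
\end{equation}
The composition $\pi\circ\rho$ is the projection onto $\Gamma_{E}$ followed by the natural map $\Gamma_{E}\to\Gamma_{E_{0}}$. In particular, $\rho(\Zh^{r})\subseteq I$.

\subsection{Constant torsors}
A torsor over $E$ that becomes defined over $K_{0}$ after extension to $E_{r}$ need not be defined over $E_{0}$. The next proposition shows that it is defined over $E_{0}$ up to a twist by a central subgroup of a finite structure group.

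\begin{proposition}\label{constant}
Let $\beta\in H^{1}(E,G)$ and assume that $\beta_{E_{r}}$ is defined over a subfield $K_{0}\subseteq E_{r}$ with residue field $E_{0}$. Then there are a finite subgroup $S\subseteq G(F)$ and a subgroup $A\subseteq Z(S)$ such that $\beta$ is induced from $S$ and
\[\ed(\beta)\leq \trdeg E_{0}+\rank A.\]
If $E_{0}=F$, then $S=A$.
\end{proposition}
\begin{proof}
Since $G$ has a sufficient finite subgroup, there is a homomorphism $\varphi:\Gamma_{K_{0}}\to G(F)$ with finite image such that $\beta_{E_{r}}=[\varphi\circ\rho]$. Set
\[S=\varphi(D)\quad\text{and}\quad A=\varphi(I).\]
By (\ref{split}), the group $A$ is central in $S$. If $E_{0}=F$, then $D=I$, thus $S=A$.

Let $\eta:\Gamma_{E}\to S$ be the restriction of $\varphi\circ\rho$ to the second factor in (\ref{splitlaurent}). The classes $[\eta]$ and $\beta$ in $H^{1}(E,G)$ have the same image over $E_{r,\infty}$, so $\beta=[\eta]$ by (\ref{injective}). In particular, $\beta$ is induced from $S$.

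For $\sigma\in\Gamma_{E}$, write $\rho(\sigma)=\rho_{1}(\sigma)\rho_{2}(\sigma)$ with $\rho_{1}(\sigma)\in I$ and $\rho_{2}(\sigma)\in D'$. Consider the homomorphisms
\[\omega=\varphi\circ\rho_{1}:\Gamma_{E}\to A\quad\text{and}\quad \psi=\varphi\circ(\pi|_{D'})^{-1}:\Gamma_{E_{0}}\to S.\]
As $\pi(\rho_{2}(\sigma))=\pi(\rho(\sigma))$ is the restriction of $\sigma$ to $\overline{E}_{0}$, we have
\begin{equation}\label{eta}
\eta(\sigma)=\omega(\sigma)\,\psi\big(\sigma|_{\overline{E}_{0}}\big).
\end{equation}

Let $s=\rank A$ and write $A$ as a product of $s$ cyclic groups. By Kummer theory, the components of $\omega$ are the characters attached to some elements $c_{1},\ldots,c_{s}\in E^{\times}$. Let $E'=E_{0}(c_{1},\ldots,c_{s})\subseteq E$. The same elements define a homomorphism $\omega':\Gamma_{E'}\to A$ whose composition with $\Gamma_{E}\to\Gamma_{E'}$ is $\omega$. Since $A$ is central in $S$, the map
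\[\eta':\Gamma_{E'}\to S,\qquad \sigma\mapsto\omega'(\sigma)\,\psi\big(\sigma|_{\overline{E}_{0}}\big),\]
is a homomorphism. By (\ref{eta}) we have $[\eta']_{E}=[\eta]=\beta$. Hence $\beta$ is defined over $E'$, and $\trdeg E'\leq \trdeg E_{0}+s$.
\end{proof}

\subsection{Ramified torsors}
Let $\theta:\Zh^{r}\to H(F)$ be a homomorphism with finite image. For any field $E$, composing $\theta$ with the first projection in (\ref{splitlaurent}) gives a class
\[\alpha_{\theta,E}\in H^{1}(E_{r},H).\]
We say that $\theta$ is \emph{nondegenerate} if the following condition holds: whenever $\Omega$ is an algebraically closed field and $\theta':\Zh^{r}\to H(F)$ is a homomorphism with finite image such that $\alpha_{\theta',\Omega}=\alpha_{\theta,\Omega}$, the image of $\theta'$ has rank $r$.

\begin{proposition}\label{ramified}
Let $\theta:\Zh^{r}\to H(F)$ be nondegenerate. If $\alpha_{\theta,E}$ is defined over a subfield $K_{0}\subseteq E_{r}$, then the value group of $K_{0}$ has rank $r$.
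\end{proposition}
\begin{proof}
Let $d\leq r$ be this rank. Since $H$ has a sufficient finite subgroup, we have $\alpha_{\theta,E}=[\varphi\circ\rho]$ for a homomorphism $\varphi:\Gamma_{K_{0}}\to H(F)$ with finite image. Let $\theta'$ be the restriction of $\varphi\circ\rho$ to $\Zh^{r}$ and let $\Omega=\overline{E}$. The map $\Gamma_{\Omega_{r}}\to\Gamma_{E_{r}}$ is the inclusion of the first factor in (\ref{splitlaurent}). Extending scalars to $\Omega_{r}$, we therefore get $\alpha_{\theta',\Omega}=\alpha_{\theta,\Omega}$, so the image of $\theta'$ has rank $r$. This image is contained in $\varphi(I)$, which is a quotient of $\Zh^{d}$. Thus $r\leq d$.
\end{proof}

We now apply both propositions to the same field of definition.

\begin{theorem}\label{product}
Assume that there is a nondegenerate homomorphism $\theta:\Zh^{r}\to H(F)$. Then
\[\ed(H\times G)\geq r+\ed(G)-z(G).\]
Moreover, if $\ed(H\times G)\leq r$, then $G$ has a sufficient finite abelian subgroup.
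\end{theorem}
\begin{proof}
Let $\beta\in H^{1}(E,G)$ be a generic torsor. The class
\[(\alpha_{\theta,E},\,\beta_{E_{r}})\in H^{1}(E_{r},H\times G)\]
is defined over a subfield $K_{0}\subseteq E_{r}$ with $\trdeg K_{0}\leq\ed(H\times G)$. Let $E_{0}$ be the residue field of $K_{0}$. By Proposition \ref{ramified} and (\ref{abhyankar}) we have
\begin{equation}\label{first}
\ed(H\times G)\geq r+\trdeg E_{0}.
\end{equation}
Let $S$ and $A$ be the groups given by Proposition \ref{constant}. By Lemma \ref{sufficient} the group $S$ is sufficient, so $\rank A\leq z(G)$. Using (\ref{edgeneric}) we obtain
\begin{equation}\label{second}
\ed(G)=\ed(\beta)\leq\trdeg E_{0}+z(G).
\end{equation}
The inequality follows from (\ref{first}) and (\ref{second}). If $\ed(H\times G)\leq r$, then $E_{0}$ is algebraic over $F$ by (\ref{first}). Hence $E_{0}=F$, and $S=A$ is abelian.
\end{proof}

\section{Finite subgroups of adjoint groups of type $A$}\label{typeA}

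In this section $G=\prod_{i=1}^{k}\gPGL_{n_{i}}$. We construct nondegenerate homomorphisms to $G$ and bound $z(G)$ from above. Let $\tilde{G}=\prod_{i}\gSL_{n_{i}}$ and let $\gmu=\prod_{i}\gmu_{n_{i}}(F)$ be the kernel of $\tilde{G}(F)\to G(F)$.

\subsection{The commutator pairing}
For commuting elements $x,y\in G(F)$ with lifts $\tilde{x},\tilde{y}\in\tilde{G}(F)$ we set
\[\langle x,y\rangle=\tilde{x}\tilde{y}\tilde{x}^{-1}\tilde{y}^{-1}\in\gmu.\]
The same element is obtained from any lifts to $\prod_{i}\gGL_{n_{i}}(F)$. For fixed $y$, the map $x\mapsto\langle x,y\rangle$ is a homomorphism on the centralizer of $y$. A homomorphism $\theta:\Zh^{r}\to G(F)$ with finite image thus gives a pairing
\[b_{\theta}:\Zh^{r}\times\Zh^{r}\to\gmu,\qquad b_{\theta}(\sigma,\tau)=\langle\theta(\sigma),\theta(\tau)\rangle,\]
whose radical contains $\Ker\theta$.

\begin{lemma}\label{pairing}
Let $\Omega$ be an algebraically closed field and let $\theta,\theta':\Zh^{r}\to G(F)$ be homomorphisms with finite image. If $\alpha_{\theta,\Omega}=\alpha_{\theta',\Omega}$, then $b_{\theta}=b_{\theta'}$.
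\end{lemma}
\begin{proof}
We have $\Gamma_{\Omega_{r}}=\Zh^{r}$, and this group acts trivially on $\tilde{G}(F)$. Choose a locally constant lift $\tilde{\theta}:\Zh^{r}\to\tilde{G}(F)$ of $\theta$. The image of $\alpha_{\theta,\Omega}$ under the connecting map $H^{1}(\Omega_{r},G)\to H^{2}(\Omega_{r},\gmu)$ is represented by the cocycle
\[c(\sigma,\tau)=\tilde{\theta}(\sigma)\tilde{\theta}(\tau)\tilde{\theta}(\sigma+\tau)^{-1},\]
and $b_{\theta}(\sigma,\tau)=c(\sigma,\tau)c(\tau,\sigma)^{-1}$. Every $2$-coboundary of an abelian group with coefficients in a trivial module is symmetric. Hence $b_{\theta}$ depends only on the cohomology class of $c$.
\end{proof}

For $m\geq 1$, let $x_{m},y_{m}\in\gGL_{m}(F)$ be given on a basis $(e_{j})_{j\in\Z/m\Z}$ of $F^{m}$ by
\[x_{m}e_{j}=\zeta_{m}^{j}e_{j},\qquad y_{m}e_{j}=e_{j+1}.\]
They satisfy $x_{m}^{m}=y_{m}^{m}=1$ and $x_{m}y_{m}=\zeta_{m}y_{m}x_{m}$. Their images generate a subgroup $P_{m}\simeq(\Z/m\Z)^{2}$ of $\gPGL_{m}(F)$. The algebras induced from $P_{m}$ are the symbol algebras of degree $m$ \cite[\S 2.5]{GS}.

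\subsection{Nondegenerate homomorphisms}
The following homomorphisms correspond to tensor products of generic symbol algebras of prime degree.

\begin{proposition}\label{nondeg}
Let $\ell$ be a prime and assume that $b=\sum_{i}v_{\ell}(n_{i})$ is positive. Then there is a nondegenerate homomorphism $\Zh^{2b}\to G(F)$.
\end{proposition}
\begin{proof}
Write $n_{i}=\ell^{a_{i}}n_{i}'$ with $\ell\nmid n_{i}'$, and $F^{n_{i}}=(F^{\ell})^{\otimes a_{i}}\otimes F^{n_{i}'}$. Altogether there are $b$ tensor factors $F^{\ell}$. Let $g_{j},h_{j}\in G(F)$ be the images of the operators which act as $x_{\ell},y_{\ell}$ on the $j$th of these factors and as the identity elsewhere. These $2b$ elements of $G(F)$ have order $\ell$ and commute with each other. Hence we may define $\theta:\Zh^{2b}\to G(F)$ by sending the standard basis to $g_{1},h_{1},\ldots,g_{b},h_{b}$.

The element $\langle g_{j},h_{j}\rangle$ has order $\ell$, and generators with different indices pair trivially. So the radical of $b_{\theta}$ is $\ell\Zh^{2b}$. If $\alpha_{\theta',\Omega}=\alpha_{\theta,\Omega}$, then $\Ker\theta'\subseteq\ell\Zh^{2b}$ by Lemma \ref{pairing}. Therefore the image of $\theta'$ maps onto $(\Z/\ell\Z)^{2b}$ and has rank $2b$.
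\end{proof}

\subsection{Centers of sufficient subgroups}
A sufficient subgroup must also account for the symbol algebras $(t_{1},t_{2})_{n_{i}}$. This bounds its center independently of the exponents $v_{p}(n_{i})$.

\begin{proposition}\label{center}
Let $S\subseteq G(F)$ be a sufficient finite subgroup. Then $Z(S)$ is isomorphic to a subgroup of $\gmu\times\gmu$. Consequently,
\[z(G)\leq 2\max_{p}\,\big|\{i\,|\, p \text{ divides } n_{i}\}\big|.\]
If $G=\gPGL_{n}$ and $S$ is abelian, then $S$ is conjugate to $P_{n}$.
\end{proposition}
\begin{proof}
Let $\theta:\Zh^{2}\to G(F)$ send the standard basis to the images of $(x_{n_{i}})_{i}$ and $(y_{n_{i}})_{i}$. As $S$ is sufficient, we have $\alpha_{\theta,F}=\alpha_{\theta',F}$ for some $\theta':\Zh^{2}\to S$. Let $g,h\in S$ be the images of the standard basis under $\theta'$. They commute, and by Lemma \ref{pairing}
\[\langle g,h\rangle=(\zeta_{n_{1}},\ldots,\zeta_{n_{k}}).\]
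Let $\tilde{g}_{i},\tilde{h}_{i}\in\gGL_{n_{i}}(F)$ be lifts of the $i$th components of $g$ and $h$, so that $\tilde{g}_{i}\tilde{h}_{i}=\zeta_{n_{i}}\tilde{h}_{i}\tilde{g}_{i}$. If $W\subseteq F^{n_{i}}$ is a subspace stable under both operators, then taking determinants on $W$ gives $\zeta_{n_{i}}^{\dim W}=1$. Thus $W=0$ or $W=F^{n_{i}}$. By Schur's lemma, only scalars commute with both $\tilde{g}_{i}$ and $\tilde{h}_{i}$. It follows that the homomorphism
\begin{equation}\label{embedding}
Z(S)\to\gmu\times\gmu,\qquad u\mapsto\big(\langle u,g\rangle,\langle u,h\rangle\big),
\end{equation}
is injective. The rank of $\gmu$ is the maximum over $p$ of the number of $n_{i}$ divisible by $p$, which gives the bound on $z(G)$.

Now let $G=\gPGL_{n}$ and assume that $S$ is abelian. The images of $g$ and $h$ under (\ref{embedding}) generate $\gmu\times\gmu$, so $g$ and $h$ generate $S$. The $n$th powers of their lifts $\tilde{g}$ and $\tilde{h}$ commute with both lifts and hence are scalars. After rescaling we may assume that $\tilde{g}^{n}=\tilde{h}^{n}=1$ and that $\tilde{g}e_{0}=e_{0}$ for some vector $e_{0}\neq 0$. In the basis $e_{j}=\tilde{h}^{j}e_{0}$ we have $\tilde{g}=x_{n}$ and $\tilde{h}=y_{n}$.
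\end{proof}

\section{Lower bounds for adjoint groups of type $A$}\label{results}

We combine Theorem \ref{product} with Propositions \ref{nondeg} and \ref{center}, adding one prime at a time.

\subsection{The main bound}
Let $G=\prod_{i=1}^{k}\gPGL_{n_{i}}$ and let $p_{1},\ldots,p_{s}$ be the distinct prime divisors of $n_{1}\cdots n_{k}$, listed in any order. For $1\leq j\leq s$ we set $a_{ij}=v_{p_{j}}(n_{i})$ and
\[G_{j}=\prod_{i=1}^{k}\gPGL_{p_{j}^{a_{ij}}},\qquad b_{j}=\sum_{i=1}^{k}a_{ij},\qquad N_{j}=\big|\{i\,|\,a_{ij}>0\}\big|.\]

\begin{theorem}\label{mainthm}
With this notation, for every $1\leq h\leq s$ we have
\[\ed(G)\geq\ed(G_{1}\times\cdots\times G_{h})+2\sum_{j=h+1}^{s}\big(b_{j}-\max\{N_{1},\ldots,N_{j-1}\}\big).\]
\end{theorem}
\begin{proof}
Write $G_{\leq j}=G_{1}\times\cdots\times G_{j}$. By (\ref{primaryeq}) we have $\ed(G)=\ed(G_{\leq s})$. Let $h<j\leq s$. By Proposition \ref{nondeg} there is a nondegenerate homomorphism $\Zh^{2b_{j}}\to G_{j}(F)$, and by Proposition \ref{center} we have
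\[z(G_{\leq j-1})\leq 2\max\{N_{1},\ldots,N_{j-1}\}.\]
Theorem \ref{product}, applied to the product $G_{j}\times G_{\leq j-1}$, gives
\[\ed(G_{\leq j})\geq\ed(G_{\leq j-1})+2b_{j}-2\max\{N_{1},\ldots,N_{j-1}\}.\]
The statement is the sum of these inequalities.
\end{proof}

When $G$ is simple, every $N_{j}$ equals $1$, and we obtain the first part of Theorem \ref{mainintro}.

\begin{corollary}\label{corPGL}
Let $m,n\geq 2$ be coprime. Then
\[\ed(\gPGL_{mn})\geq\ed(\gPGL_{n})+2\sum_{\ell\mid m}\big(v_{\ell}(m)-1\big),\]
where $\ell$ runs over the prime divisors of $m$. In particular, the first inequality in \textup{(\ref{maxsum})} is strict if neither $m$ nor $n$ is squarefree.
\end{corollary}
\begin{proof}
Apply Theorem \ref{mainthm} to $G=\gPGL_{mn}$, taking for $p_{1},\ldots,p_{h}$ the prime divisors of $n$. For the last statement, use also the inequality with $m$ and $n$ interchanged.
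\end{proof}

The second part of Theorem \ref{mainintro} is contained in the next corollary.

\begin{corollary}\label{corstrict}
Let $p$ be a prime divisor of $n$. Then
\begin{equation}\label{eachp}
\ed(\gPGL_{n})\geq\ed_{p}(\gPGL_{n})+2\sum_{\ell\mid n,\ \ell\neq p}\big(v_{\ell}(n)-1\big).
\end{equation}
Hence, if $n$ is divisible by the squares of $e\geq 1$ distinct primes, then
\[\ed(\gPGL_{n})\geq\max_{p}\,\ed_{p}(\gPGL_{n})+2(e-1).\]
\end{corollary}
\begin{proof}
Let $a=v_{p}(n)$. By Section \ref{primary} we have
\[\ed_{p}(\gPGL_{n})=\ed_{p}(\gPGL_{p^{a}})\leq\ed(\gPGL_{p^{a}}),\]
so (\ref{eachp}) follows from Theorem \ref{mainthm} with $p_{1}=p$ and $h=1$. For each $p$ dividing $n$, at least $e-1$ terms of the sum in (\ref{eachp}) are positive and none is negative. Finally, $\ed_{p}(\gPGL_{n})=0$ if $p$ does not divide $n$.
\end{proof}

\begin{remark}
By (\ref{MR}) we have $\ed_{p}(\gPGL_{p^{2}})=p^{2}+1$. Thus, if $n$ is the square of a product of $e$ distinct primes and $p$ is the largest of them, then
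\[\max_{\ell}\,\ed_{\ell}(\gPGL_{n})=p^{2}+1\quad\text{and}\quad\ed(\gPGL_{n})\geq p^{2}+2e-1.\]
For $n=36$ these numbers are $10$ and $12$. Essential dimension does not increase under an extension of the base field, so the numerical lower bound holds over every field of characteristic $0$.
\end{remark}

For groups with many simple factors, the gain can exceed the essential $p$-dimensions themselves.

\begin{corollary}\label{corratio}
Let $q\geq 7$ be a prime with $q\equiv\pm 3\pmod{10}$, let $M=(q^{2}+1)/10$, and let
\[G=\gPGL_{q^{2}}\times(\gPGL_{9})^{M}\times(\gPGL_{4})^{2M}\times(\gPGL_{5})^{5M}.\]
Then $\max_{p}\ed_{p}(G)=10M$ and $\ed(G)\geq 26M-2$.
\end{corollary}
\begin{proof}
We have $\ed_{q}(\gPGL_{q^{2}})=10M$, $\ed_{3}(\gPGL_{9})=10$, $\ed_{2}(\gPGL_{4})=5$, and $\ed_{5}(\gPGL_{5})=2$. By Section \ref{primary} it follows that $\ed_{p}(G)\leq 10M$ for every $p$, with equality for $p=q$. Order the primes as $q,3,2,5$. Then
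\[(N_{1},\ldots,N_{4})=(1,M,2M,5M)\quad\text{and}\quad(b_{1},\ldots,b_{4})=(2,2M,4M,5M).\]
Theorem \ref{mainthm} with $h=1$ gives
\[\ed(G)\geq 10M+2\big((2M-1)+(4M-M)+(5M-2M)\big)=26M-2.\qedhere\]
\end{proof}

For $q=7$ we get a group of essential dimension at least $128$ whose essential $p$-dimensions are all at most $50$.

\subsection{Cyclic algebras}
It remains to prove Theorem \ref{secintro}. For this we use the second statement of Theorem \ref{product}.

\begin{theorem}\label{thmcyclic}
Let $n$ be an integer with at least two distinct prime divisors. Then the following conditions are equivalent.

\noindent$(1)$ $\ed(\gPGL_{n})=2$.

\noindent$(2)$ For each prime $p$ dividing $n$, every central simple algebra of degree $p^{v_{p}(n)}$ over a field extension of $F$ is cyclic.

\noindent$(3)$ Every central simple algebra of degree $n$ over a field extension of $F$ is cyclic.
\end{theorem}
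\begin{proof}
Assume (1). Let $q=p^{v_{p}(n)}$ and $H=\gPGL_{n/q}$. Since $n/q>1$, Proposition \ref{nondeg} provides a nondegenerate homomorphism $\Zh^{r}\to H(F)$ with $r\geq 2$. By (\ref{primaryeq}) we have $\ed(H\times\gPGL_{q})=2\leq r$. Hence, by Theorem \ref{product}, the group $\gPGL_{q}$ has a sufficient finite abelian subgroup. By Proposition \ref{center} this subgroup is conjugate to $P_{q}$. Therefore every algebra of degree $q$ is induced from $P_{q}$, which proves (2).

A tensor product of cyclic algebras of pairwise coprime degrees is cyclic, so (2) implies (3) by (\ref{primaryeq}). If (3) holds, then $\ed(\gPGL_{n})\leq 2$, as $(a,b)_{n}$ is defined over $F(a,b)$. The opposite inequality follows from Proposition \ref{nondeg} and Theorem \ref{product}, applied with $H=\gPGL_{n}$ and $G$ trivial.
\end{proof}

Every algebra of degree $2$ is cyclic. For $n=2p$ with $p$ an odd prime, condition (2) therefore says exactly that all algebras of degree $p$ over extensions of $F$ are cyclic. This gives the last statement of Theorem \ref{secintro}.

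\end{document}
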